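\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Lang}{\mathcal{L}}
\newcommand{\NEXP}{\mathrm{NEXP}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\eps}{\epsilon}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\title{The Complexity of Auction Design for a Risk Averse Seller}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A risk averse seller maximizes the expectation of a concave function $U$ of revenue. If $U$ is linear and the buyers' values are independent, then Myerson's auction is optimal and is easy to run. For general $U$, Bhalgat, Chakraborty and Khanna gave a $(1-1/e-\eps)$-approximation to the optimal dominant strategy incentive compatible (DSIC) multi-unit auction, and noted that no succinct description of the optimum is known.

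We show that Myerson's theorem has no efficient counterpart. For {\em every} fixed concave utility function that is piecewise smooth, efficiently computable and not linear, the optimal DSIC auction problem is NEXP-complete. This holds even for approximation within a factor $1-n^{-\gamma}$, for any $\gamma>0$, when supply is unlimited and each of the $n$ independent buyers has at most two possible values. Without any complexity assumption, it follows that there is no FPTAS, and that no polynomial time rule maps bids to the outcome of an optimal auction. Unless $\NEXP=\mathrm{MA}$, near-optimal auctions do not even have polynomial size circuits.

We also give a $(1-\eps)$-approximate DSIC mechanism for $k$ units and arbitrary independent distributions. It runs in time $2^{2^{\poly(k/\eps)}}$ times a polynomial in the input size. The doubly exponential factor is necessary unless NEXP has much faster algorithms than are known.
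\end{abstract}

\section{Introduction}

Selling identical items to buyers with independent, single parameter values is the standard example of a tractable mechanism design problem. Myerson \cite{M81} solved it for a seller who maximizes expected revenue. His auction is deterministic and DSIC, and it computes its outcome from the bids in polynomial time. With unlimited supply, it posts a monopoly price to each buyer. We ask what remains of this theory when the seller maximizes $\E[U(\text{revenue})]$ for a concave function $U$.

\paragraph{Optimal DSIC Mechanisms:}
Bhalgat, Chakraborty and Khanna \cite{BCK11} initiated the algorithmic study of this question. They showed how to compute sequential posted prices that obtain a $(1-1/e-\eps)$ fraction of the optimal DSIC utility. The structure and the complexity of the optimum remained open. Sundararajan and Yan \cite{SY10} had earlier given constant factor guarantees for regular distributions, using mechanisms that do not depend on $U$.

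Risk aversion gives the seller a reason to make one buyer's price depend on the other bids, even when the buyers do not compete for supply.

\smallskip
\noindent{\em Example.} There are two items and two buyers, each with value $1$ or $2$ with equal probability. Posting price $1$ to one buyer and price $2$ to the other yields revenue $1$ or $3$. Suppose instead that buyer $1$ is offered the price $v_2$ and buyer $2$ is offered $3-v_1$. The high price is used as often as before, but the revenues on the four value vectors are now $1,2,2,3$. The mean is unchanged and the variance is halved.
\smallskip

Our main result (Theorem~\ref{thm:hard}) is that finding the best such hedge is as hard as any problem in nondeterministic exponential time. It is a dichotomy. Within a broad class of utility functions, which includes $\sqrt t$, $\ln(1+t)$, $1-e^{-t}$ and $\min\{t,1\}$, the linear ones are covered by Myerson's theorem, and every other one gives a NEXP-complete problem. The hard instances have unlimited supply, two-point distributions and polynomially bounded numbers, and the gap is inverse polynomial. Since NEXP is known to differ from both P and NP, we obtain unconditional impossibility results (Corollary~\ref{cor:hard}). In particular, no characterization of the optimal auction can be evaluated in polynomial time, as virtual value maximization can.

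Earlier hardness results for auctions concern much lower classes, and draw on other sources of difficulty. NP-hardness is known for general deterministic mechanism design \cite{CS02} and for correlated values \cite{PP11}, and \#P-hardness is known for several items \cite{DDT14,LLW26}. The closest result for independent single parameter buyers is due to Diakonikolas et al.\ \cite{DPPS12}, who showed that meeting a welfare target and a revenue target simultaneously is weakly NP-hard.

\begin{table}[t]
\centering
\begin{tabular}{|p{2.8cm}||p{7.3cm}|p{4.4cm}|}
\hline
Seller & DSIC & BIC\\ \hline
Risk neutral & Optimal, in poly time \cite{M81} & Optimal, in poly time \cite{M81}\\ \hline
Risk averse &
$1-1/e-\eps$ in poly time \cite{BCK11}\newline
$1-\eps$ for fixed $k$ [Theorem~\ref{thm:scheme}]\newline
$1-n^{-\gamma}$ is NEXP-complete [Theorem~\ref{thm:hard}] &
$\eps$-BIC with additive loss $\eps$, in pseudo-poly time \cite{BGM13}\\ \hline
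\end{tabular}
\caption{Auctions of $k$ units to $n$ independent buyers.}\label{tab}
\end{table}

\paragraph{Comparison with BIC Mechanisms:}
For a risk neutral seller, Bayesian incentive compatibility (BIC) offers no advantage over dominant strategies \cite{M81,GGKMS13}. A risk averse seller can use a BIC mechanism to pass all risk to risk neutral buyers \cite{EF99}. For general utilities, Bhalgat, Gollapudi and Munagala \cite{BGM13} compute an $\eps$-BIC mechanism with additive loss $\eps$. Their running time is polynomial in $1/\eps$ on instances with polynomially bounded numbers, such as ours. Risk aversion thus separates the two design problems exponentially (Table~\ref{tab}).

\paragraph{Approximation Schemes:}
For any fixed number of units we obtain a $(1-\eps)$-approximation, for arbitrary distributions and arbitrary concave $U$ (Theorem~\ref{thm:scheme}). We do not settle whether a polynomial time approximation scheme exists for unbounded $k$, or whether the problem stays hard for identically distributed buyers. Our lower bound uses the definition of DSIC in \cite{BCK11}, which requires truthfulness for every outcome of the mechanism's coins. It does not apply to mechanisms that are only truthful in expectation.

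\subsection{Overview of Techniques}
With unlimited supply and two-point values, a DSIC mechanism is a strategy in a hat guessing game. Each buyer's price is a one-bit function of everybody else's value. This connection is due to Aggarwal et al.\ \cite{AFG05}, who used it to derandomize auctions. We first show that hat games with a polynomial time referee are NEXP-hard, with a gap. The proof combines the theorem of Babai, Fortnow and Lund \cite{BFL91} with two standard tools, self-correction \cite{BF90} and routing networks (used for proof checking in \cite{PS94}).

The main obstacle is that an auction has no referee. The seller's utility depends only on the sum of the payments, which carries $O(\log n)$ bits, and $U$ is not ours to choose. We overcome this in three steps. First, logarithmically many new players create polynomially many positions, at each of which a referee reads a single clause or a single answer bit. Such a referee needs only two weighted sums, packed into digits as in reductions to subset sum \cite{K72}. Second, we add one player for each accepted value of these sums. Using a parity strategy, these players can cancel the sum exactly when the referee accepts. Third, we tune the value distributions so that the seller's objective becomes the second moment of what is left uncancelled. This is a Taylor expansion if $U$ is curved somewhere. If $U$ is piecewise linear, we add buyers who turn a kink of $U$ into a parabola.

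\paragraph{Organization:}
Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:hard} proves the lower bound, with two arguments deferred to Appendix~\ref{sec:omitted}. Section~\ref{sec:scheme} presents the approximation scheme.

\section{Preliminaries}\label{sec:prelim}

\head{Multi-Unit Auctions:}
A {\em market} has $k$ identical items and $n$ buyers, each of whom wants one item. The values $v_i\ge0$ are independent, and their distributions are given as explicit finite lists of rationals. Supply is {\em unlimited} if $k\ge n$.

\head{DSIC Mechanisms:}
A deterministic DSIC mechanism offers each buyer $i$ a price in $[0,\infty]$ that depends only on $v_{-i}$. The buyer receives an item and pays this price if $v_i$ is at least the price. At most $k$ buyers may be served. Every deterministic, truthful and ex post individually rational mechanism is dominated in revenue, on every value vector, by one of this form. As in \cite{BCK11}, a randomized DSIC mechanism is a distribution over deterministic ones, so some optimal mechanism is deterministic.

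Raising a price to the next point of the buyer's support changes no allocation, and with unlimited supply an infinite price can be replaced by the top of the support. Neither change lowers the revenue. We assume these changes have been made when bounding the utility of a mechanism.

\head{Utility and Optimality:}
The seller's utility $U$ is concave and non-decreasing, with $U(0)=0$. We write $U(\M)$ for the expected utility of the revenue of a mechanism $\M$, and $\OPT$ for its maximum over DSIC mechanisms. We call $U$ {\em admissible} if, in addition, it is continuous, it is $C^3$ on $(0,\infty)$ outside a finite set of rational points, and $U(t)$ can be computed to $b$ bits in time polynomial in $b$ and the length of the rational $t$. At a fixed smooth point, finite differences then give $U'$ and $U''$ to $b$ bits in polynomial time.

\head{Hat Games:}
There are $n$ players and a vector $x\in\{0,1\}^n$. A {\em strategy} gives each player $i$ an answer that depends only on $x_{-i}$. Equivalently, it labels the edges of the cube, and player $i$ announces the label of the edge through $x$ in direction $i$. In a {\em sign strategy} the answers are $e_i\in\{\pm1\}$, and we put
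\[ \sigma_i=e_i\,(2x_i-1). \]
Thus $\sigma_i$ changes sign whenever $x_i$ is flipped. Any family of $\pm1$ functions with this property comes from a sign strategy.

\head{Two Known Results:}
Besides the Cook--Levin theorem and the time hierarchy theorems (see \cite{AB09}), we use the following.

\begin{lemma}[\cite{BFL91}; see \cite{AB09}]\label{lem:bfl}
Every language $\Lang\in\NEXP$ has a randomized polynomial time verifier that, on input $I$, non-adaptively reads bits of a proof $\pi:\{0,1\}^d\to\{0,1\}$, where $d=\poly(|I|)$. If $I\in\Lang$, some proof is always accepted. Otherwise every proof is accepted with probability at most $1/2$.
\end{lemma}

\begin{lemma}[\cite{B64}]\label{lem:benes}
Every permutation of $\{0,1\}^N$ is a composition of $2N-1$ stages, with directions $1,2,\ldots,N,\ldots,2,1$, where each stage exchanges the endpoints of some edges in its direction.
\end{lemma}

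\section{Risk Averse Seller: Hardness of Optimal DSIC Mechanisms}\label{sec:hard}

We begin with the main theorem and its consequences.

\begin{theorem}\label{thm:hard}
Fix an admissible utility function $U$ that is not linear, and fix $\gamma>0$. Given a market with $n$ buyers and a rational $\theta>0$, it is NEXP-complete to distinguish $\OPT\ge\theta$ from $\OPT\le(1-n^{-\gamma})\theta$. Hardness holds even if supply is unlimited, every buyer has at most two values, and all numerators and denominators in the input are at most $n$.
\end{theorem}

\begin{corollary}\label{cor:hard}
For each such $U$, the following hold, even for unlimited supply and at most two values per buyer.
\begin{enumerate}
\item[(a)] For some $c>0$, no deterministic algorithm approximates $\OPT$ within a factor $1-\eps$ in time $O(2^{(L/\eps)^c})$ on inputs of length $L$. In particular, there is no FPTAS.
\item[(b)] There is no way to choose an optimal deterministic DSIC mechanism for each market so that a deterministic polynomial time algorithm computes the outcome from the market and the bids.
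\item[(c)] If, for some $\gamma>0$, every market has a $(1-n^{-\gamma})$-approximate DSIC mechanism whose prices are computed by polynomial size circuits, then $\NEXP=\mathrm{MA}$.
\end{enumerate}
\end{corollary}

The conclusion of (c) is equivalent to $\NEXP\subseteq\mathrm{P/poly}$ \cite{IKW02}.

The reduction passes through the following problem. A {\em balancing instance} is a list of pairs $(r_i,h_i)$, where $h_i\in[2,3]$ and both $r_i$ and $r_ih_i$ are positive integers. Its total weight is $W=\sum_i r_i$. The bits $x_i$ are independent with $\Prb[x_i=1]=1/h_i$. The variable $\zeta_i=h_ix_i-1$ has mean $0$ and variance $h_i-1$. The {\em imbalance} of a sign strategy is the integer-valued random variable
\[ Z=\sum_i r_i\,e_i(x_{-i})\,\zeta_i . \]

Fix $\Lang\in\NEXP$ and an input $I$. Throughout this section, ``polynomial'' means polynomial in $|I|$, and $1/\beta$ denotes a polynomially bounded integer that may change from lemma to lemma. We state the two halves of the reduction now and prove them later in the section.

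\begin{lemma}\label{lem:balance}
A balancing instance of polynomial total weight can be computed from $I$ in polynomial time, with the following property. If $I\in\Lang$, some strategy has $Z\equiv0$. Otherwise every strategy has $\E[Z^2]\ge\beta$.
\end{lemma}

\begin{lemma}\label{lem:market}
Let $U$ be admissible and not linear. Given a balancing instance and an integer $1/\delta$, one can construct in time $\poly(W,\log(1/\delta))$ a market with unlimited supply, at most two values per buyer, and numerators and denominators at most $(W/\delta)^{O(1)}$. There are reals $C=\Theta(1)$ and $\kappa\ge(\delta/W)^{O(1)}$, computable in polynomial time to any given number of bits, such that:
\begin{enumerate}
\item[(i)] for every strategy, some DSIC mechanism $\M$ has $U(\M)\ge C-\kappa(\E[Z^2]+\delta)$;
\item[(ii)] every deterministic DSIC mechanism $\M$ determines a strategy with $U(\M)\le C-\kappa(\E[Z^2]-\delta)$, and each answer $e_i(x_{-i})$ can be read from the outcome of $\M$ on one bid vector.
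\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
For membership, guess the exponentially large table of prices, check the supply constraint, and evaluate the expected utility. For hardness, combine the two lemmas with $\delta=\beta/4$. Then $\OPT\ge C-\kappa\beta/4$ if $I\in\Lang$, and $\OPT\le C-3\kappa\beta/4$ otherwise. The relative gap is inverse polynomial, so a threshold $\theta$ with $O(\log|I|)$ bits can be computed. Adding polynomially many buyers of value $0$ makes the gap at least $n^{-\gamma}$, and makes all numerators and denominators at most $n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hard}]
(a) By the time hierarchy theorem, some language in EXP cannot be decided in time $O(2^{|I|})$. The reduction decides it with one call in which $L/\eps$ is polynomial.

(b) Let the instance of Lemma~\ref{lem:balance} have $n'$ players, and apply Lemma~\ref{lem:market} with $\delta=3^{-n'-1}$. If $I\in\Lang$, the strategy determined by an optimal mechanism has $\E[Z^2]\le2\delta<3^{-n'}$. Every $x$ has probability at least $3^{-n'}$ and $Z$ is an integer, so $Z\equiv0$. If $I\notin\Lang$, then $Z(x)\ne0$ for some $x$. The supposed algorithm lets us evaluate $Z(x)$ in polynomial time, so $\Lang\in\mathrm{coNP}$. Hence $\NEXP=\mathrm{EXP}=\mathrm{coNP}$. Since EXP is closed under complement, $\NEXP=\mathrm{NP}$, which contradicts the nondeterministic time hierarchy theorem.

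(c) Use Theorem~\ref{thm:hard} with $\gamma/2$. Merlin sends, for each $i$, a circuit that maps $v_{-i}$ to a price. With unlimited supply, any such circuits define a DSIC mechanism. Utilities are polynomially bounded and $\theta=\Theta(1)$, so Arthur can estimate the expected utility accurately enough by sampling.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:market}}\label{sec:smooth}

Suppose first that $U''(w)<0$ at some point $w>0$ near which $U$ is $C^3$. We may take $w$ rational, and monotonicity gives $U'(w)>0$. Otherwise $U$ is piecewise linear, and Appendix~\ref{sec:kink} reduces that case to this one. Constants in $O(\cdot)$ depend only on $U$.

Let $\rho=-U''(w)/U'(w)$, and let $1/\eta$ be an integer with $\eta=\Theta(\delta/W^3)$, for a small enough constant. For each player $i$, create a buyer with low value $2\eta r_i$ and high value $2\eta r_ih_i$. The high value has a rational probability $q_i$ satisfying
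\[ h_iq_i=1+\eta\rho\, r_i(h_i-1)+O(\eta^2). \]
Add one buyer whose value is always $w-2\eta W$.

Let $x_i$ indicate that buyer $i$ is high. Mechanisms correspond to sign strategies: $e_i=-1$ if buyer $i$ is offered the low price, that is, if he wins with his low value, and $e_i=+1$ otherwise. In both cases he pays $2\eta r_i+\eta r_i(1+e_i)\zeta_i$. The revenue is therefore
\begin{equation}\label{eq:rev}
R=w+\eta(T+Z),\qquad\text{where } T=\sum_i r_i\zeta_i\ \text{ and }\ |T+Z|\le4W .
\end{equation}

Write $\E'$ for expectation under the probabilities $q_i$, and $\E$ for expectation in the balancing instance. The two distributions are at total variation distance $O(\eta W)$. Put $V_i=r_i^2(h_i-1)$. Since $e_i$ is independent of $x_i$,
\[ \E'[T+Z]=\sum_i r_i\,(1+\E'[e_i])\,\E'[\zeta_i]=\eta\rho\sum_iV_i\,(1+\E[e_i])+O(\eta^2W^3). \]
For $j\ne i$, the product $\zeta_je_i$ does not depend on $x_i$, so $\E[\zeta_je_i\zeta_i]=0$. Hence $\E[TZ]=\sum_iV_i\E[e_i]$, and
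\[ \E'[(T+Z)^2]=\sum_iV_i+2\sum_iV_i\,\E[e_i]+\E[Z^2]+O(\eta W^3). \]
Now expand $U$ to second order at $w$. By the choice of $\rho$, the terms containing $\E[e_i]$ cancel, and we obtain
\[ \E'[U(R)]=U(w)+\frac{\eta^2|U''(w)|}{2}\Big(\sum_iV_i-\E[Z^2]\Big)+O(\eta^3W^3). \]
Take $\kappa=\eta^2|U''(w)|/2$ and $C=U(w)+\kappa\sum_iV_i$. By the choice of $\eta$, the error term is at most $\kappa\delta$, which gives both (i) and (ii).\qed

\subsection{Hat Games Decided by Two Sums}

Our starting point is a hat game with an unrestricted polynomial time referee. The proof is in Appendix~\ref{sec:hat}.

\begin{lemma}\label{lem:hat}
One can compute from $I$, in polynomial time, a circuit $\Pi(x,a_1,\ldots,a_N)$, where $x\in\{0,1\}^N$ and the answers $a_i$ are bit strings, with the following property. If $I\in\Lang$, some strategy $a_i(x_{-i})$ satisfies $\Pi$ for all $x$. Otherwise every strategy violates $\Pi$ on at least a $\beta$ fraction of the $x$.
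\end{lemma}

A {\em two-sum game} consists of positive integers $g_1,\ldots,g_n$ with sum $g$, and a set $G$ of integer points of $[-g,g]^2$ with $G=-G$. A sign strategy {\em wins} at $x$ if
\[ (X,Y):=\Big(\sum_ig_i\sigma_i,\ \sum_ig_ix_i\sigma_i\Big)\in G . \]
The next lemma is the core of the reduction. It replaces $\Pi$ by a referee who sees only logarithmically many bits.

\begin{lemma}\label{lem:twosum}
A two-sum game with polynomial $g$ can be computed from $I$ in polynomial time, with the following property. If $I\in\Lang$, some strategy wins everywhere. Otherwise every strategy loses on at least a $\beta$ fraction of the cube.
\end{lemma}

\begin{proof}
Take $\Pi$ from Lemma~\ref{lem:hat}. Build a 3CNF formula $\varphi$ whose variables are $c_0,\ldots,c_N$, the answer bits $a_{i\ell}$, and auxiliary variables. It is chosen so that $(c,a)$ extends to a satisfying assignment if and only if $\Pi(x,a)$ holds for $x_i=c_0\oplus c_i$. Add a {\em reference} variable $z$. Create one {\em check} for each clause, one for each $c_i$, and one for each $a_{i\ell}$. A check involves $z$ together with the variables of its clause, or together with its single variable. So it involves at most four variables.

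\head{Wiring.}
Give the variables distinct nonzero names in $\{0,1\}^s$ and the checks distinct names in $\{0,1\}^s$, where $s=O(\log|I|)$. Consider the cube $\{0,1\}^s\times\{0,1\}^s\times\{0,1\}^4$, of dimension $m=2s+4$. Place check $t$ at the vertex $u_t=(0,t,0)$. If $v$ is the $p$th variable of $t$, draw the path
\[ (0,t,0)\to(0,t,\mathbf 1_p)\to(v,t,\mathbf 1_p)\to(v,t,0)\to(v,0,0), \]
where $\mathbf 1_p$ is the $p$th unit vector and each arrow is a shortest path. Let $H_v$ be the union of the paths drawn for $v$. It is connected, and it has an edge at $u_t$ for every check $t$ that involves $v$. An edge on one of the first two legs determines $(t,p)$. An edge on one of the last two legs has $v\ne0$ as its first block and does not change that block. Hence the graphs $H_v$ are pairwise edge-disjoint.

\head{Weights.}
The game has $N$ {\em main} players with bits $x$, and $m$ {\em position} players with bits $u$. Let $B=2N^2+1$. Main player $i\in\{1,\ldots,N\}$ has weight $1+Bi$, and position player $j\in\{0,\ldots,m-1\}$ has weight $B^23^j$. The total weight is polynomial. Writing $\sigma'_j$ and $e'_j$ for the signs of the position players, we have
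\[ X=S_0+BS_1+B^2\sum_j3^j\sigma'_j,\qquad Y=T_0+BT_1+B^2\sum_j3^ju_j\sigma'_j . \]
Here $S_0=\sum_i\sigma_i$, $S_1=\sum_ii\sigma_i$, $T_0=\sum_ix_i\sigma_i$ and $T_1=\sum_iix_i\sigma_i$ all lie in $[-N^2,N^2]$. Balanced digit expansions are unique. So $(X,Y)$ determines $S_0,S_1,T_0$, the position $u$, and the labels $e'_j$ of all edges of the $m$-cube at $u$.

Given a sign $F$, say that the main players show {\em pattern $0$} if every $\sigma_i$ equals $F$. Say that they show {\em pattern $i$} if $\sigma_i=-F$ and all the others equal $F$. The sums reveal both events. Pattern $0$ holds exactly when $FS_0=N$, and pattern $i$ holds exactly when $FS_0=N-2$ and $FS_1=N(N+1)/2-2i$.

\head{The referee.}
At every position $u$, the referee requires that, for each $v$, all edges of $H_v$ at $u$ carry the same label. If $u=u_t$, let $F$ be the label of $H_z$ at $u$, and give each other variable of $t$ the value $1$ if its label equals $F$, and $0$ otherwise. The referee then also requires the following.
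\begin{itemize}
\item If $t$ is the check of a clause, the clause is satisfied.
\item If $t$ is the check of $c_i$, where $0\le i\le N$, the main players show pattern $i$, and $c_i\equiv\lfloor FT_0/2\rfloor\pmod2$.
\item If $t$ is the check of $a_{i\ell}$, the main players show pattern $i$ when $a_{i\ell}=1$, and pattern $0$ when $a_{i\ell}=0$.
\end{itemize}
Let $G$ be the set of pairs in $[-g,g]^2$ that have expansions of the above form and meet these requirements. Negating $(X,Y)$ negates all sums and labels and preserves $u$, so $G=-G$.

Let $|x|=\sum_ix_i$. Pattern $0$ gives $FT_0=|x|$, and pattern $i$ gives $FT_0=|x|-2x_i$. So the congruences say exactly that $c_0\equiv\lfloor|x|/2\rfloor$ and $c_0\oplus c_i=x_i$ for $i\ge1$.

\head{Completeness.}
Let $a_i(x_{-i})$ always satisfy $\Pi$. For each $x$, extend these answers and the required values of $c_0,\ldots,c_N$ to a satisfying assignment of $\varphi$. Put $F(x)=(-1)^{|x|}$. In the copy $\{x\}\times\{0,1\}^m$, label $H_z$ with $F(x)$, label every other $H_v$ with $F(x)$ or $-F(x)$ according to the value of $v$, and label the remaining edges arbitrarily. This defines the strategy of the position players.

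Let the main players show the required pattern at the checks of the $c_i$ and $a_{i\ell}$, and pattern $0$ everywhere else. At each $u$, the product $\sigma_iF(x)$ is either constant or determined by a bit of $a_i(x_{-i})$. Since $F(x)$ changes sign with $x_i$, so does $\sigma_i$. We therefore have a legal strategy, and it wins everywhere.

\head{Soundness.}
Take any sign strategy. Define $a_{i\ell}(x)=1$ if main player $i$ gives different answers $e_i$ at the check of $a_{i\ell}$ and at the check of $c_0$, both in the copy indexed by $x$. Otherwise put $a_{i\ell}(x)=0$. This does not depend on $x_i$, so it is a strategy for the game of Lemma~\ref{lem:hat}.

Suppose the sign strategy wins at $(x,u)$ for every $u$. By connectivity, each $H_v$ carries a single label in the copy indexed by $x$. These labels define an assignment that satisfies $\varphi$ and has $c_0\oplus c_i=x_i$. By the pattern requirements, its answer bits are the $a_{i\ell}(x)$. Hence $\Pi(x,a(x))$ holds. If $I\notin\Lang$, this is impossible for an inverse polynomial fraction of the $x$, and the strategy loses somewhere in each of those copies. Since $2^m$ is polynomial, the lemma follows.
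\end{proof}

\subsection{Proof of Lemma~\ref{lem:balance}}

Take the game of Lemma~\ref{lem:twosum}, with $n$ players, and let $K=2g+1$. Give player $i$ the parameters $h_i=2+1/K$ and $r_i=2Kg_i$. Then $r_ie_i\zeta_i=2g_i\sigma_i(K+x_i)$, so these players contribute $2\Lambda$ to the imbalance, where $\Lambda=KX+Y$. As $|Y|\le g$, the number $\Lambda$ determines $(X,Y)$. The strategy therefore wins if and only if $\Lambda$ lies in the symmetric set $G'=\{KX+Y:(X,Y)\in G\}$.

Since $|\Lambda|\le(K+1)g$, we may add two opposite pairs of unattainable integers to $G'$, so that $|G'|\ge4$. Let $M=1+(K+1)g+\sum_{t\in G'}|t|$. For each $t\in G'$, add a player of weight $M+t$. Add one further player, called $*$, of weight $(|G'|-2)M$. All new players have $h=2$, so each contributes its weight times its sign $\sigma$. The total weight is polynomial. Put $b_t=(1+\sigma_*\sigma_t)/2\in\{0,1\}$. Using $\sum_{t\in G'}t=0$, we get
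\[ Z=2\sigma_*\Big(\sigma_*\Lambda+\sum_{t\in G'}t\,b_t+M\Big(\sum_{t\in G'}b_t-1\Big)\Big). \]
By the choice of $M$, we have $Z=0$ if and only if exactly one $b_t$ equals $1$ and this $t$ equals $-\sigma_*\Lambda$.

Suppose that $I\in\Lang$. Take a strategy that always wins, and let $\Lambda(x)$ be its sum. Let $y$ denote the bits of the new players, and let $\chi=(-1)^{|y|}$. Multiply the answers of the old players by $\chi$. Put $\sigma_*=\chi$, put $\sigma_t=\chi$ for $t=-\Lambda(x)$, and put $\sigma_t=-\chi$ for all other $t$. Each new sign changes with its owner's bit, so this is a legal strategy. It has $Z\equiv0$.

Suppose that $I\notin\Lang$. For each fixed $y$, the old players follow a strategy for the two-sum game, and $|Z|\ge1$ wherever that strategy loses. Since $n<K$, every $x$ has probability at least
\[ \Big(\frac K{2K+1}\Big)^n\ge2^{-n}\Big(1-\frac n{2K+1}\Big)\ge2^{-n-1}. \]
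Hence $\E[Z^2]$ is at least half of the losing fraction in Lemma~\ref{lem:twosum}.\qed

\section{Risk Averse Seller: An Approximation Scheme for Bounded Supply}\label{sec:scheme}

In this section $U$ is any concave non-decreasing function with $U(0)=0$, given by an evaluation oracle.

\begin{theorem}\label{thm:scheme}
For every market with $k$ items and every $\eps>0$, there is a DSIC mechanism with expected utility at least $(1-\eps)\OPT$ whose outcome is computable from the market and the bids in time $2^{2^{\poly(k/\eps)}}$ times a polynomial in the input size.
\end{theorem}

The hard instances of Theorem~\ref{thm:hard} have $k=n$ and $\eps=1/\poly(n)$. If the first factor could be improved to $2^{2^{(k/\eps)^{o(1)}}}$, sampling the mechanism would decide every language in NEXP in randomized time $2^{2^{|I|^{o(1)}}}$.

\head{Overall Idea:}
Only a few buyers are likely to have values high enough to matter, and we optimize over their prices by exhaustive search. A small reserved group absorbs the unsold items. Separating huge prices and rounding the rest on the scale of $U$ are ideas from \cite{BCK11}. We assume that $m=1/\eps$ is an integer and prove the bound $(1-6\eps)\OPT$, which suffices.

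\head{The Mechanism:}
Put $K=m(4km+1)$. Let $H$ and $p_0$ be the least nonnegative numbers such that
\[ \sum_i\Prb[v_i>H]\le\eps\qquad\text{and}\qquad\sum_i\Prb[v_i>p_0]\le K . \]
Then $p_0\le H$. If $p_0>0$, then $\sum_i\Prb[v_i\ge p_0]>K$, so we can greedily split the buyers into $m$ groups, each with $\sum\Prb[v_i\ge p_0]\ge4km$. If $p_0=0$, split them into $m$ groups arbitrarily. Choose one group uniformly at random as the {\em reserve}, and call the other buyers {\em regular}.

Divide $[0,U(H)]$ into $km^2$ intervals of equal length. For each interval, put in a set $P_i$ the smallest point of buyer $i$'s support that lies in $(p_0,H]$ and has utility in that interval, if there is one. If $v_i$ can exceed $H$, also put in $P_i$ a support point $p_i^*>H$ that maximizes $U(p)\Prb[v_i\ge p]$ over $p>H$. Buyer $i$ is {\em active} if $v_i$ is at least some point of $P_i$. His {\em rounded value} is then the largest such point.

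A {\em table} for a set $S$ of regular buyers is a deterministic DSIC mechanism for $S$ that reads only rounded values and uses prices in $P_i\cup\{\infty\}$. Its {\em score} is the expectation of $U(\text{payments}+p_0\cdot\text{number of unsold items})$, given that the buyers in $S$ are active.

The mechanism finds the set $S$ of active regular buyers. If $|S|\le mK$, it runs the table for $S$ with the highest score, breaking ties in a fixed way. Otherwise it sells nothing to regular buyers. It then offers the remaining items to the reserve, in a fixed order, at price $p_0$.

A regular buyer $i$ faces the price assigned by the table for $S\cup\{i\}$, or $\infty$ if this set is too large. That price does not depend on his bid, and an inactive bid cannot meet it. So the mechanism is DSIC for every choice of the reserve. There are $2^{2^{\poly(k/\eps)}}$ tables for $S$, which gives the running time.

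\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
We use two facts. First, if disjoint sets of buyers pay $R_1,\ldots,R_s$ out of a total $R$, then concavity gives $U(R-R_j)\ge(1-R_j/R)U(R)$, and so
\begin{equation}\label{eq:drop}
\sum_{j=1}^sU(R-R_j)\ge(s-1)\,U(R).
\end{equation}
Second, fixing $v_i$ in a DSIC mechanism leaves a DSIC mechanism for the other buyers. So, if $R_i$ is the payment of buyer $i$,
\begin{equation}\label{eq:cond}
\E\big[\mathbf 1[v_i>t]\,U(R-R_i)\big]\le\Prb[v_i>t]\cdot\OPT .
\end{equation}
We now turn an optimal mechanism into a family of tables.

{\em Removing the reserve.} Fix the reserve's values in the best way and discard its payments. This gives a mechanism $\M_1$ for the regular buyers. By \eqref{eq:drop}, its expected utility is at least $(1-\eps)\OPT$ on average over the choice of reserve.

{\em Huge values.} Call a value huge if it exceeds $H$. Set each buyer's price to $\infty$ whenever another regular buyer has a huge value. On every value vector, the utility lost is at most $\sum_i\mathbf 1[v_i>H]\,U(R-R_i)$. This follows from subadditivity of $U$ if one value is huge, and from \eqref{eq:drop} with $s=2$ if several are. By \eqref{eq:cond}, the expected loss is at most $\eps\OPT$.

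Next, when no other regular buyer has a huge value, replace any price above $H$ for buyer $i$ by $p_i^*$, if it is defined. This affects only vectors on which no other buyer can win. So it preserves feasibility, and by the choice of $p_i^*$ it does not reduce the expected utility. Call the result $\M_2$.

{\em Too many active buyers.} If more than $mK$ regular buyers have $v_i>p_0$, then \eqref{eq:drop} gives $mK\cdot U(R)\le\sum_{i:v_i>p_0}U(R-R_i)$. By \eqref{eq:cond}, such vectors contribute at most $\eps\OPT$ to $U(\M_2)$.

{\em Rounding.} Each buyer's support is divided into consecutive classes, one for each rounded value and one for the inactive values. Draw a representative of each class independently from the conditional distribution. Run $\M_2$ on the representatives of the reported classes. Serve the active winners, and charge each of them the lowest rounded value with which he would still win. For every draw of the representatives and every $S$, this is a table. Averaged over the draw, the vector given to $\M_2$ has the original distribution.

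Consider a winner of $\M_2$ who pays $p$. If $p\le p_0$, then he now either pays more than $p_0$ or leaves an item unsold, which the score credits at $p_0$. If $p>p_0$, then he is active and pays at least the rounded value $\hat p$ of $p$, and $U(p)-U(\hat p)\le\eps^2U(H)/k$. By concavity, the total loss over at most $k$ winners is at most $\eps^2U(H)$. If $H>0$, then $\sum_i\Prb[v_i\ge H]>\eps$, so posting price $H$ shows that $\OPT\ge\eps U(H)/2$. The loss is therefore at most $2\eps\OPT$.

The best tables thus have expected score at least $(1-5\eps)\OPT$. If $p_0=0$, the score is the utility from the regular buyers. Otherwise, Chebyshev's inequality shows that with probability at least $1-\eps$, at least $k$ reserve buyers accept price $p_0$. This event is independent of the regular buyers, and when it occurs every remaining item is sold. The expected utility is therefore at least $(1-\eps)(1-5\eps)\OPT$.
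\end{proof}

\appendix
\section{Omitted Proofs from Section~\ref{sec:hard}}\label{sec:omitted}

\subsection{Proof of Lemma~\ref{lem:hat}}\label{sec:hat}

\head{Uniform queries.}
We first modify the verifier of Lemma~\ref{lem:bfl} so that each query is uniformly distributed. Let $\mathbb F$ be a field of characteristic two with $d+2\le|\mathbb F|=O(d)$. The new proof is a function $\Gamma:\mathbb F^d\to\mathbb F$, which is meant to be the multilinear extension of $\pi$. To read $\pi(z)$, choose a fresh uniform $y\in\mathbb F^d$, read $\Gamma(z+ty)$ at $d+1$ fixed distinct nonzero values of $t$, and interpolate at $t=0$. Take the bit to be $1$ if the result is $1$, and $0$ otherwise. If an address $z$ is repeated, make the reads but reuse the first result.

Completeness is preserved. For an arbitrary $\Gamma$, the decoded bits are distributed as if they were read from a random proof $\pi$ with independent entries. So soundness is preserved too.

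We now have a verifier with random string $x\in\{0,1\}^N$ and queries $f_1(x),\ldots,f_s(x)$, each uniform in $\mathbb F^d\cong\{0,1\}^D$. By padding, $N>D$. Let $f_0(x)$ be the first $D$ bits of $x$.

\head{The game.}
A {\em packet} is a pair consisting of an address in $\{0,1\}^D$ and a symbol in $\mathbb F$. For each query $j$, the players route packets through the stages of Lemma~\ref{lem:benes}. For every $j$ and every stage in direction $i$, player $i$ announces the packets at the two ends of his edge before the stage, and whether they are exchanged. This determines the packet at $x$ both before and after the stage. Each player $i>D$ also announces one symbol. The circuit $\Pi$ checks the following.
\begin{enumerate}
\item The symbols announced by the players $i>D$ are all equal. Let $\omega(x)$ be the symbol of player $N$.
\item For each $j$, the packet at $x$ before the first stage is $(f_0(x),\omega(x))$, and the packet at $x$ after each stage equals the packet at $x$ before the next stage.
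\item For each $j$, the final packet at $x$ has address $f_j(x)$. The verifier, with random string $x$, accepts the symbols in the final packets.
\end{enumerate}

\head{Completeness.}
Let $\Gamma$ be a proof that is always accepted. Each player $i>D$ can announce $\Gamma(f_0(x))$, which does not depend on $x_i$. All fibers of $f_0$ and $f_j$ have the same size, so some permutation of the cube brings a packet with address $f_j(x)$ to each $x$. The players describe its routing, which exists by Lemma~\ref{lem:benes}.

\head{Soundness.}
Let $I\notin\Lang$, and suppose that $\Pi$ fails on an $\alpha$ fraction of the $x$. For $i>D$, the function $\omega$ agrees at the two ends of any edge in direction $i$ whose ends both satisfy $\Pi$, since player $i$ gives the same answer at both. Resampling bit $i$ of a uniform $x$ therefore changes $\omega$ with probability at most $\alpha$. Resampling the last $N-D$ bits one at a time changes it with probability at most $N\alpha$. Fixing the best choice of the resampled bits, we get a function $\Gamma$ with
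\[ \Prb[\omega(x)\ne\Gamma(f_0(x))]\le N\alpha . \]

Whether an edge is exchanged is a function of the edge, so each announced stage is a permutation. For uniform $x$ and fixed $j$, each of the $2N$ points on the route that ends at $x$ is therefore uniform. With probability at least $1-3sN\alpha$, all points on all $s$ routes satisfy $\Pi$, and $\omega=\Gamma\circ f_0$ at all $s$ starting points. In that case the $j$th final packet is $(f_j(x),\Gamma(f_j(x)))$ for every $j$, and the verifier accepts $\Gamma$ on $x$. Hence $1-3sN\alpha\le1/2$, and we may take $\beta=1/(6sN)$.\qed

\subsection{Proof of Lemma~\ref{lem:market} for Piecewise Linear Utilities}\label{sec:kink}

After rescaling money and utility, we may assume that $U(t)=t$ on $[0,1]$, and that $U(t)\le1+\lambda(t-1)$ for $t\ge1$, for some rational $\lambda\in[0,1)$. Let
\[ Q(t)=t-(1-\lambda)\,t^2/2 . \]
On $[0,1]$ the slope of $Q$ lies in $[\lambda,1]$. Apply Section~\ref{sec:smooth} to $Q$, with $w=1/2$ and with $\delta/2$ in place of $\delta$. This gives an {\em old} market and numbers $C,\kappa$. By \eqref{eq:rev}, all possible revenues of the old market belong to a known list $0=t_0<t_1<\cdots<t_J=1$ with $J=O(W)$. Put $d_j=t_j-t_{j-1}$ and $\Delta=\max\{3/10,\,U(3/2)-1\}$.

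Let $1/\tau$ be an integer with $\tau=\Theta(\kappa\delta)$, for a small enough constant. The new market consists of:
\begin{itemize}
\item the old buyers, with their values multiplied by $\tau$;
\item a {\em large} buyer, with value $2/5$ or $1-\tau$, each with probability $1/2$;
\item for each $j\in\{1,\ldots,J\}$, a {\em lottery} buyer with low value $\tau d_j$ and high value $1/2$, who is high with probability $q_j=\tau\,(Q(t_j)-Q(t_{j-1}))/\Delta$.
\end{itemize}
We have $\sum_jq_j=O(\tau)$. Rounding each $q_j$ to a rational, within $\tau^2/J$, changes expected utilities by $O(\tau^2)$. For a set $A$ of lottery buyers, write $d(A)=\sum_{j\in A}d_j$ and $q(A)=\sum_{j\in A}q_j$.

Fix a mechanism, and condition on the values $x$ of the old buyers. Consider the value vector on which all lottery buyers are low and the large buyer is high. On this vector, let $\tau R^{\hi}$ be the total payment of the old buyers, and let $A^{\hi}$ be the set of lottery buyers who are offered price $1/2$. Define $R^{\lo}$ and $A^{\lo}$ in the same way, with the large buyer low. As functions of $x$, both $R^{\hi}$ and $R^{\lo}$ are revenues of DSIC mechanisms in the old market. There are three events to consider.

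{\em At least two lottery buyers are high.} The utility is at most $2$ plus the number of high lottery buyers, so this event contributes $O(\tau^2)$.

{\em Only lottery buyer $j$ is high.} This has probability $q_j(1-O(\tau))$. His price does not depend on his own value, so it is given by $b^{\hi}=\mathbf 1[j\in A^{\hi}]$ and $b^{\lo}=\mathbf 1[j\in A^{\lo}]$. Up to $O(\tau)$, the conditional expected utility under the better of the two prices for the large buyer is
\[ \max\Big\{\frac25+\frac{b^{\lo}+b^{\hi}}4,\ \ \frac{b^{\lo}}4+\frac{U(1+b^{\hi}/2)}2\Big\}=\frac12+\frac{b^{\lo}}4+\frac{\Delta\,b^{\hi}}2 . \]

{\em No lottery buyer is high.} This has probability $1-\sum_jq_j+O(\tau^2)$. If the large buyer is offered his high price, the conditional expected utility is
\[ \frac12\,U\big(1+\tau(R^{\hi}-d(A^{\hi}))\big)+\frac\tau2\big(R^{\lo}+1-d(A^{\lo})\big). \]

Suppose the large buyer is offered the better price in the second event and the high price in the third. Adding the contributions, the expected utility given $x$ is
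\begin{align*}
\frac12&+\frac12\Big[U\big(1+\tau(R^{\hi}-d(A^{\hi}))\big)-1+\Delta\,q(A^{\hi})\Big]\\
&+\Big[\frac\tau2+\sum_{j\in A^{\lo}}\Big(\frac{q_j}4-\frac{\tau d_j}2\Big)\Big]+\frac\tau2R^{\lo}+O(\tau^2).
\end{align*}
Concavity of $Q$ gives $\Delta\,q(A)\le\tau Q(d(A))$, with equality when $A$ is an initial segment. Since the slope of $Q$ lies in $[\lambda,1]$, for all $R,D\in[0,1]$ we have
\[ U(1+\tau(R-D))-1+\tau Q(D)\le\tau Q(R). \]
The first bracket is thus at most $\tau Q(R^{\hi})$, with equality for $A^{\hi}=\{j:t_j\le R^{\hi}\}$. The second bracket has maximum value $c=\tau/2+\sum_j\max\{0,\,q_j/4-\tau d_j/2\}$. So the expected utility given $x$ is at most
\begin{equation}\label{eq:kink}
\frac12+c+\frac\tau2\big(Q(R^{\hi})+R^{\lo}\big)+O(\tau^2).
\end{equation}
If the large buyer is instead offered his low price in the third event, the expected utility given $x$ is $2/5+O(\tau)<1/2$. Hence \eqref{eq:kink} is an upper bound for every mechanism.

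Conversely, take any two mechanisms for the old market, with prices in the supports and revenues $R^{\hi}$ and $R^{\lo}$. The choices made above attain \eqref{eq:kink} up to $O(\tau^2)$, and none of them makes a buyer's price depend on his own value.

The maximum of $\E[R^{\lo}]$ is the sum $\mathrm{Rev}$ of the old buyers' monopoly revenues. Now put
\[ C'=\frac12+c+\frac\tau2\,(C+\mathrm{Rev}),\qquad\kappa'=\frac{\tau\kappa}2 . \]
By the choice of $\tau$, the error $O(\tau^2)$ is at most $\kappa'\delta/2$. Taking expectations in \eqref{eq:kink} and applying Section~\ref{sec:smooth} to $R^{\hi}$ gives (i) and (ii) with $C'$ and $\kappa'$. In (ii), the strategy is read from the old buyers' allocations when the large buyer is high and all lottery buyers are low.\qed

\end{document}
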